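# Reaching the Clustering Threshold with Coupled Spin Systems and Local Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the cavity method, a random solution of a sparse constraint satisfaction problem is described locally by a Markov chain indexed by a tree. The clustering threshold is the point beyond which distant spins retain information about the spin at the root. Local algorithms have long been predicted to work up to this point, but this has been proved only in special models or to leading order in a large parameter.

We prove it for all finite-state models: every non-reconstructible Markov chain on a unimodular tree is a weak limit of outputs of local algorithms. It follows that, for every $k\ge3$, random regular and Erdős–Rényi graphs can be properly $k$-colored in polynomial time up to their clustering threshold. We also obtain independent sets of density $(\ln d+(1-o(1))\ln\ln d)/d$ in every $d$-regular graph of large girth.

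The algorithm sends a wave along a seeded chain of coupled copies of the spin system. We show that it tracks an idealized evolution, with an error bound that does not deteriorate with the number of rounds.

## 1 Introduction

Let $(T,o)$ be a random rooted, locally finite, marked tree. We assume that it is *unimodular* [2], meaning that

$$\mathbb E\sum_{v}g(T,o,v)=\mathbb E\sum_v g(T,v,o)\tag{1}$$

for every nonnegative, measurable, isomorphism-invariant $g$. The main examples are the $d$-regular tree and the Poisson($d$) Galton–Watson tree. They are the local limits of the random $d$-regular graph and of $G(n,d/n)$.

Let $\mathcal A$ be a finite alphabet with $|\mathcal A|\ge2$. The marks specify a law $\pi_v$ on $\mathcal A$ for each vertex, and a coupling $P_{uv}$ of $\pi_u$ and $\pi_v$ for each edge. Put $\psi_{uv}=P_{uv}/(\pi_u\otimes\pi_v)$, with $0/0=0$. The associated *Markov chain* $\sigma$ has the law $\mu$ whose marginal on each finite subtree $U$ is

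$$\mu(\sigma_U)=\prod_{v\in U}\pi_v(\sigma_v)\prod_{uv\in E(U)}\psi_{uv}(\sigma_u,\sigma_v).\tag{2}$$

The chain is *non-reconstructible* if

$$\mathsf I_R:=\mathbb E\, I\big(\sigma_o;(\sigma_v)_{\operatorname{dist}(o,v)\ge R}\big)\longrightarrow0\qquad\text{as }R\to\infty,\tag{3}$$

where the mutual information is computed for fixed $T$. Following [15, 19], the *clustering threshold* of a model is the point where (3) begins to fail.

In a *local algorithm*, every vertex and edge carries an independent uniform seed. The output at $v$ is an isomorphism-invariant measurable function of the marks and seeds within a fixed distance of $v$.

Krzakala et al. [15] predicted that local Monte Carlo methods work up to the clustering threshold. Achlioptas and Coja-Oghlan [1] showed that clustering agrees, to leading order, with the point where known algorithms stop. To our knowledge, it has remained open whether any efficient algorithm reaches the threshold itself in general. We show that a local algorithm does.

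Our approach resembles, in outline, the analysis of spatially coupled codes by Rush, Hsieh and Venkataramanan [24]. There, a hard system is replaced by a chain of coupled systems, and decoding spreads from an easy end. A conditional distribution lemma then shows that the real iterates follow an idealized recursion, called state evolution. We have two corresponding tasks:

1. Build a seeded chain along which an idealized wave travels with little loss.
2. Make a real algorithm follow this wave.

Our graph is given and cannot be redesigned, so we couple copies of the spin system on the same graph. The second task also needs a new ingredient. The bounds in [24] deteriorate with the number of iterations, while our loss is small only when that number is large. We therefore correct each message as it is sent, so that its conditional law is exactly the ideal one.

**Related work.** For random $k$-SAT, the algorithm of [9] matches the predicted clustering threshold to leading order in $k$. Decimation guided by belief propagation stops well below it [10, 23]. For independent sets, the large-$d$ guarantees we know have the form $(\ln d+O(1))/d$ [16, 25]. Building on [12], Rahman and Virág [22] showed that local algorithms cannot exceed $(1+o(1))\ln d/d$.

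Lyons [17] discusses which tree-indexed chains are factors of i.i.d. Nam, Sly and Zhang [20] construct exact factors for the Ising chain at large degree, up to a constant multiple of its reconstruction threshold. Shriver [26] shows that non-reconstructible chains without hard constraints can be realized on random regular graphs. That second moment argument gives no algorithm. Spatial coupling was applied to constraint satisfaction in [3, 13], where it changes the graph ensemble.

Several of our tools have precedents. Inserting edges and repairing nearby spins is the plan of Efthymiou's coloring sampler [11]. Comparing a forward process with a backward one is the basis of annealed importance sampling [21]. Our state evolution is a form of the dynamic cavity method [14], and its entropy accounting uses the vertex-minus-edge entropy of [4, 8]. The correction step is related to a lemma of Maurer, Pietrzak and Renner [18] on interactive systems that agree until a failure event.

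### 1.1 Structure of the paper and main contributions

Sections 2 and 3 define the coupled chain and the algorithm. Section 4 bounds the loss of the idealized wave. The results appear in Section 5:

- Theorem 1 shows that local algorithms approximate every non-reconstructible chain.
- Theorem 2 is the non-asymptotic bound from which it follows.
- Theorem 3 gives proper colorings up to the clustering threshold.
- Corollary 5.1 gives the bound for independent sets, and Corollary 5.2 characterizes the limits of local algorithms.

Section 6 derives Theorem 2 from two lemmas, which are proved in Section 7. The remaining proofs are in the appendices.

**Notation.** We write $N_r(v)$ for the ball of radius $r$ around $v$, and $[L]=\{1,\dots,L\}$. Logarithms are natural. The symbol $\mathbb E$ averages over the tree and its marks. Identity (1) extends to absolutely integrable $g$. It is preserved by adding i.i.d. marks, and by passing to the root's component after an invariant deletion of edges [2].

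## 2 Coupled chain construction

Until Section 5, assume that all degrees are at most $\Delta$, where $\Delta\ge2$. The construction has two integer parameters: the *coupling length* $L\ge1$ and the *block radius* $R\ge1$.

Give each edge an independent uniform *stage* in $[L]$ and an independent uniform orientation. We write $e=(u,v)$ for an edge with tail $u$ and head $v$. Give the vertices independent uniform labels, which serve only to order lists. The marked tree together with these data is the *environment* $\omega$. All laws below are conditional on $\omega$.

Let $F_j$ be the spanning forest formed by the edges of stage at most $j$. Thus $F_0$ has no edges and $F_L=T$.

**Definition 2.1.** Let $e=(u,v)$ have stage $j$. Its *block* $B_e$ consists of the vertices at distance less than $R$ from $u$ in $F_{j-1}$. Its *boundary* $\partial_e$ consists of those at distance exactly $R$ in $F_{j-1}$. The edge is *isolated* if no other edge of stage $j$ has an endpoint in $N_{2R}(u)$.

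For distinct isolated edges of one stage, the sets $B_e\cup\partial_e\cup\{v\}$ are disjoint. Root $B_e\cup\partial_e$ at $u$, and call $v$ the parent of $u$. Let $\partial(w)$ be the set of boundary vertices equal to or descended from $w$.

**Definition 2.2.** The *coupled chain* $(\sigma^0,\dots,\sigma^L)$ is generated backward from $\sigma^L\sim\mu$. To obtain $\sigma^{j-1}$ from $\sigma^j$, update the block of each isolated edge $e=(u,v)$ of stage $j$, using fresh randomness. First draw

$$\sigma_u^{j-1}\sim\mu\big(\sigma_u=\cdot\mid\sigma_{\partial_e}=\sigma^j_{\partial_e}\big).\tag{4}$$

Then move outward. For each other $w\in B_e$, with parent $p$, draw

$$\sigma_w^{j-1}\sim\mu\big(\sigma_w=\cdot\mid\sigma_p=\sigma_p^{j-1},\ \sigma_{\partial(w)}=\sigma^j_{\partial(w)}\big).\tag{5}$$

All remaining spins are shared by the two copies. We denote the joint law by $\mathsf P$. Here and below, a conditional law of $\sigma_w$ given a null event is taken to be $\pi_w$.

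**Lemma 2.1.** *On each component $C$ of $F_j$, the configuration $\sigma^j_C$ has the marginal law $\mu_C$.*

*Proof.* Use downward induction on $j$. A component $C$ of $F_{j-1}$ lies inside a component of $F_j$, so $\sigma^j_C\sim\mu_C$. By the Markov property, (4)–(5) resample a block $B_e\subseteq C$ from its conditional law under $\mu_C$ given $C\setminus B_e$. Such an update preserves $\mu_C$. No update changes another's boundary, and only finitely many affect any finite set of vertices. ∎

Copy $0$ has no constraints and acts as the seed. Each later copy carries a $1/L$ fraction more of them.

## 3 The message passing algorithm for the coupled chain

The algorithm traverses the chain forward. We first describe its uncorrected *forward rule*.

Each vertex draws $\sigma_v^0\sim\pi_v$. Stage $j\in[L]$ has three steps, of which the first two run in the block of every isolated edge $(u,v)$ of that stage.

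1. *Inward pass, $R$ rounds.* Each boundary vertex sends its spin to its parent. Each $w\in B_e$ concatenates what it receives into a list $y_w$, indexed by $\partial(w)$. If $w\ne u$, it passes this list to its parent.
2. *Outward pass, $R$ rounds.* Starting at $u$, each $w\in B_e$ receives the stage-$j$ spin $a$ of its parent $p$ and draws
$$\sigma_w^j\sim\mu\big(\sigma_w=\cdot\mid\sigma_p=a,\ \sigma_{\partial(w)}=y_w\big).\tag{6}$$
Vertices outside the blocks keep their spins.
3. *Exchange, two rounds.* On every edge of $F_j$, first the tail and then the head announces its stage-$j$ spin.

There are $L(2R+2)$ rounds. In each round, an edge carries at most one message. The direction and the finite alphabet of that message are determined by $\omega$.

### 3.1 State evolution

The *transcript* $\tau_{vw}$ is the sequence of messages on the edge $vw$. The *record* $S_v$ consists of $\sigma_v^0,\dots,\sigma_v^L$ and the transcripts of the edges at $v$. Every message is a function of the spins. Hence transcripts and records are also defined under $\mathsf P$. Let $\mathsf P_v$ be the law of $S_v$ under $\mathsf P$.

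A *player* is a randomized procedure that produces the messages of one side of an edge, using only the past. Its *kernel* $K(\tau)$, for a partial transcript $\tau$, is the probability that it produces its entries of $\tau$ when fed the other side's entries.

We will repeatedly use a **product rule**. When procedures with independent randomness interact, the probability of given transcripts is the product of their kernels. Indeed, those transcripts occur exactly when each procedure responds correctly to the prescribed inputs, and these events are independent. In particular, a player affects the rest of a system only through its kernel.

The *ideal player* for $w$ on the edge $wv$ draws each message from its conditional law under $\mathsf P$, given the past of that edge. After a history of probability zero, it draws uniformly. Call its kernel $\kappa_{wv}$. By the chain rule,

$$\mathsf P(\tau_{vw}=\tau)=\kappa_{vw}(\tau)\,\kappa_{wv}(\tau).\tag{7}$$

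State evolution at $v$ is the experiment in which $v$ follows the forward rule against independent ideal players. Its record then has the law

$$\mathsf Q_v(S_v)=f_v(S_v)\prod_{w\sim v}\kappa_{wv}(\tau_{vw}).\tag{8}$$

Here $f_v$ is $\pi_v(\sigma_v^0)$ times the probabilities of the draws (6) made by $v$. It vanishes on records in which $v$ disobeys the rule.

Finally, let $\lambda_{vw}$ be the kernel of the player formed by $v$ together with ideal players on all its edges other than $vw$. If state evolution were exactly self-consistent, then $\lambda_{vw}$ and $\kappa_{vw}$ would give the same transcript law against $\kappa_{wv}$.

### 3.2 Correcting the messages

Each vertex $v$ has a *core*, which runs the forward rule. Between the core and each incident edge $vw$ we place a *gate* with its own randomness.

Fix $\gamma\in(0,1)$. Abbreviate $\kappa=\kappa_{vw}$ and $\lambda(z\mid\tau)=\lambda_{vw}(\tau z)/\lambda_{vw}(\tau)$. Define $\alpha(\varnothing)=1-\gamma$ and

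$$\alpha(\tau z)=\begin{cases}\alpha(\tau),&\text{if $z$ is sent by $w$},\\ \min\{\alpha(\tau)\lambda(z\mid\tau),\ \kappa(\tau z)\},&\text{if $z$ is sent by $v$}.\end{cases}\tag{9}$$

The gate operates as follows.

- It starts open with probability $1-\gamma$. Once closed, it stays closed.
- While open, it relays incoming messages to the core. If the core proposes $z$ after the transcript $\tau$, the gate relays $z$ with probability $\alpha(\tau z)/(\alpha(\tau)\lambda(z\mid\tau))$. Otherwise it closes.
- A closed gate, including one that has just closed, sends $z$ on the edge with probability proportional to $\kappa(\tau z)-\alpha(\tau z)$. Here $\tau$ is the transcript on the edge. If all these weights vanish, it draws uniformly.
- Toward the core, a closed gate acts as the ideal player $\kappa_{wv}$, continuing the core's own transcript.

The output $\widehat\sigma_v$ is the final spin of the core. By (2) and Definition 2.2, the kernels used at $v$ depend only on the environment within distance $O(LR)$. So this is a local algorithm of radius $O(LR)$.

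### 3.3 Measuring the deviation from state evolution

Set

$$D_v=\mathrm{KL}(\mathsf P_v\,\|\,\mathsf Q_v),\qquad \delta_v=d_{\rm TV}(\mathsf P_v,\mathsf Q_v)\le\sqrt{D_v},$$

where the bound follows from Pinsker's inequality. Taking the marginal on one edge gives

$$d_{\rm TV}\big(\lambda_{vw}\kappa_{wv},\ \kappa_{vw}\kappa_{wv}\big)\le\delta_v.\tag{10}$$

## 4 Progress of the wave according to state evolution

When an isolated edge $e=(u,v)$ is inserted, the forward rule adjusts the block to the spin at $v$. It cannot adjust the boundary. The next proposition says that the information between $v$ and this boundary is the entire loss at such an edge.

**Proposition 4.1.** *For $e=(u,v)$, let $c_e=I(\sigma_v;\sigma_{\partial_e})$ if $e$ is isolated, and $c_e=I(\sigma_u;\sigma_v)$ otherwise. Both are computed under $\mu$. Then*

$$\mathbb E D_o=\mathbb E\sum_{e\text{ with head }o}c_e\ \le\ \eta:=\Delta\,\mathsf I_R+\frac{\Delta^{2R+3}\ln|\mathcal A|}{L}.\tag{11}$$

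The proof is in Appendix A.

**Remark 4.1.** The quantity $D_o$ covers all $L$ stages together, but it is an average under $\mathsf P$. It does not exclude an instability that carries the uncorrected forward rule far from $\mathsf P$. The gates are there to prevent this.

## 5 Main result

**Theorem 1.** *Let $\mu$ be a non-reconstructible finite-state Markov chain on a locally finite unimodular tree. For every $r\ge1$ and $\epsilon>0$, some local algorithm has an output $\widehat\sigma$ satisfying*

$$\mathbb E\,d_{\rm TV}\big(\operatorname{Law}(\widehat\sigma_{N_r(o)}\mid T),\ \mu_{N_r(o)}\big)\le\epsilon.$$

Hard constraints are allowed, and no rate of decay in (3) is needed. The theorem rests on the following bound, which holds for every chain.

**Theorem 2.** *Suppose that all degrees are at most $\Delta$, and that $\eta<1$ in (11). With $\gamma=\eta^{1/4}$, the algorithm of Section 3 satisfies*

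$$\mathbb E\,d_{\rm TV}\big(\operatorname{Law}(\widehat\sigma_{N_1(o)}\mid T),\ \mu_{N_1(o)}\big)\le5\Delta\,\eta^{1/4}.\tag{12}$$

*Proof of Theorem 1.* Delete all edges at vertices of degree above $\Delta$. This is a local operation, and it does not increase $\mathsf I_R$. For large $\Delta$ it changes $N_r(o)$ with probability at most $\epsilon/2$. We may therefore assume bounded degrees.

Let $\rho_v=\sigma_{N_r(v)}$, listed in an order given by additional i.i.d. marks. These patterns lie in a finite alphabet. Given $\rho_v$, the spins in different branches at $v$ are independent. Moreover, the patterns in a branch are determined by $\rho_v$ and that branch's spins. Hence $\rho$ is a Markov chain, and its one- and two-vertex laws are local functions of the marks.

To check (3) for $\rho$, take $R>2r$ and let $Y$ be the spins at distance at least $R-r$ from $o$. Reveal $N_r(o)$ in breadth-first order. A vertex $w$ with parent $p$ contributes

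$$I(\sigma_w;Y_w\mid\sigma_p)\le I(\sigma_w;Y_w)$$

to $I(\rho_o;Y)$, where $Y_w$ is the part of $Y$ below $w$. The inequality holds because $\sigma_p,\sigma_w,Y_w$ form a Markov chain. By (1),

$$\mathbb E\,I(\rho_o;Y)\le\Delta^{r+1}\mathsf I_{R-2r}\longrightarrow0.$$

Apply Theorem 2 to $\rho$, taking first $R$ and then $L$ large. This gives an output $\widehat\rho$ whose error in (12) is at most any prescribed $\epsilon'$. Let $\widehat\sigma_v$ be the central entry of $\widehat\rho_v$.

If neighboring patterns agree on their overlaps throughout $N_r(o)$, then $\widehat\sigma_{N_r(o)}=\widehat\rho_o$. By (1), this agreement fails with probability at most $\Delta^{r+1}\epsilon'$. The total error is at most $(1+\Delta^{r+1})\epsilon'$, which can be made smaller than $\epsilon/2$. ∎

**Remark 5.1.** The theorem concerns local statistics. We do not claim to sample the Gibbs measure of a finite graph, or to represent $\mu$ exactly as a factor of i.i.d. We also prove nothing about uncorrected Monte Carlo dynamics.

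### 5.1 Choosing the parameters

To make (12) at most $\epsilon$, choose $R$ so that $\Delta\mathsf I_R\le\frac12(\epsilon/5\Delta)^4$. Then choose $L$ so that the second term in (11) obeys the same bound. If $\mathsf I_R$ decays exponentially, the radius of the algorithm is polynomial in $1/\epsilon$.

To run a rule on a finite graph, approximate it in probability by a finite table that reads finitely many seed bits in a bounded ball. A vertex whose ball is too large or contains a cycle outputs a default value. The running time is linear, with a constant depending on the model and the accuracy.

In the random $d$-regular graph and in $G(n,d/n)$, the neighborhoods of two uniform vertices converge to independent copies of the limiting tree. By Chebyshev's inequality, the fraction of vertices at which a given local event holds therefore converges in probability to its probability on the tree.

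**Remark 5.2.** Constraints of bounded arity fit this framework: give each constraint its own vertex, carrying the tuple of its variables. Suppose a belief propagation fixed point is a measurable function of the limiting tree and defines a non-reconstructible chain on satisfying assignments. Theorem 1 then gives a linear-time algorithm that violates an arbitrarily small fraction of the constraints.

### 5.2 Colorings and independent sets

The *$k$-coloring chain* has $\pi_v$ uniform on $[k]$ and $P_{uv}$ uniform on pairs of distinct colors. For this chain, the remaining errors can be removed.

**Theorem 3.** *Let $k\ge3$, and let $G_n$ be a uniform random $d$-regular graph or $G(n,d/n)$. If the $k$-coloring chain on the limiting tree is non-reconstructible, then a randomized polynomial-time algorithm finds a proper $k$-coloring of $G_n$ with probability tending to one.*

The proof is in Appendix B. On regular trees, Sly [27] proved non-reconstruction for

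$$d\le k\big(\ln k+\ln\ln k+1-\ln2-o_k(1)\big).$$

This gives an explicit range for Theorem 3. For large $k$, it differs from the range of greedy coloring only in lower-order terms. The theorem itself holds up to the exact threshold for each $k$.

**Corollary 5.1.** *For every sufficiently large $d$, a local algorithm finds an independent set of expected density at least*

$$\frac{\ln d+\ln\ln d-\ln\ln\ln d-3}{d}$$

*in every $d$-regular graph of sufficiently large girth. It attains this density with high probability in a random $d$-regular graph.*

*Proof.* In the hard-core chain with parameter $x$, a neighbor of an occupied vertex is empty. A neighbor of an empty vertex is occupied with probability $x/(1+x)$. The density is $x/(1+2x)$, and the fugacity is $x(1+x)^{d-1}$. Bhatnagar, Sly and Tetali [6] proved non-reconstruction for fugacities below

$$\frac{(\ln2-o(1))\ln^2d}{2\ln\ln d}.$$

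Take $x=(\ln d+\ln\ln d-\ln\ln\ln d-2)/d$. The fugacity is at most

$$xe^{xd}=(e^{-2}+o(1))\frac{\ln^2d}{\ln\ln d},$$

and $e^{-2}<(\ln2)/2$. Apply Theorem 1 with $r=1$ and $\epsilon=1/(4d)$. Discard every occupied vertex that has an occupied neighbor. The remaining density is at least $x-2x^2-1/(4d)$, which exceeds the stated bound for large $d$. ∎

The leading term is optimal for local algorithms [22]. The second term is an unbounded additive improvement in the numerator over [16, 25].

### 5.3 Sharpness of the condition

Condition (3) cannot be dropped. Consider the symmetric Ising chain with edge correlation $\theta$ on the $d$-regular tree, $d\ge3$. It is non-reconstructible exactly when $(d-1)\theta^2\le1$ [7], and its correlation at distance $m$ is $\theta^m$. For a local algorithm, this correlation is at most $(m+1)(d-1)^{-m/2}$ in absolute value [5]. The conclusion of Theorem 1 therefore fails for every reconstructible chain in this family.

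Once hidden states are allowed, non-reconstruction describes local algorithms completely. Mark the $d$-regular tree with a proper $d$-coloring of its edges. Call a chain *homogeneous* if $\pi_v$ is constant and $P_{uv}$ depends only on the color of $uv$.

**Corollary 5.2.** *On this tree, a finite-valued process is a weak limit of outputs of local algorithms if and only if it is a weak limit of processes $(\varphi(\sigma_v))_v$. Here $\sigma$ ranges over homogeneous, finite-state, non-reconstructible chains, and $\varphi$ over functions of one spin.*

*Proof.* Sufficiency is Theorem 1. For necessity, approximate a local algorithm by one that reads finitely many seed bits in a ball. Let $\sigma_v$ list these bits, indexed by words in the edge colors. As in the proof of Theorem 1, $\sigma$ is a Markov chain. It is homogeneous, and $\sigma_o$ is independent of all sufficiently distant spins. ∎

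## 6 Proof of Theorem 2

### 6.1 Outline

We first show that a gate looks like an ideal player from both sides, even after it closes. An induction over rounds then shows that every core follows state evolution exactly. Consequently a failure at one edge does not raise the failure probability elsewhere, and a union bound over one star is enough.

### 6.2 Gate lemma

**Lemma 6.1.** *Consider the gate of $v$ on the edge $vw$, and let $t\ge0$.*

(a) *If the player inside has kernel $\lambda_{vw}$ for $t$ rounds, then the kernel seen from outside is $\kappa_{vw}$ for $t$ rounds.*

(b) *If the player outside has kernel $\kappa_{wv}$ for $t$ rounds, then the kernel seen from inside is $\kappa_{wv}$ for $t$ rounds.*

(c) *If the two players have independent randomness and have these kernels throughout, the gate closes with probability at most $\gamma+\delta_v/\gamma$.*

### 6.3 Conditional distribution lemma

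**Lemma 6.2.** *Fix $\omega$ and run the algorithm of Section 3. The record of the core of each vertex $v$ has the law $\mathsf Q_v$. Each of its gates closes with probability at most $\gamma+\delta_v/\gamma$.*

### 6.4 Completion of the proof

From $S_o$, extract the final spin of $o$ and the final spins announced by its neighbors. Under $\mathsf P_o$, this tuple has the law $\mu_{N_1(o)}$. By Lemma 6.2, the corresponding tuple in the core's record has a law within $\delta_o$ of it.

If both gates stay open on every edge at $o$, that tuple equals $\widehat\sigma_{N_1(o)}$. For fixed $\omega$, the total variation error is thus at most

$$\delta_o+\sum_{w\sim o}\Big(2\gamma+\frac{\delta_o+\delta_w}{\gamma}\Big).$$

Proposition 4.1 gives $\mathbb E\delta_o\le\sqrt\eta$, and (1) gives $\mathbb E\sum_{w\sim o}\delta_w\le\Delta\sqrt\eta$. The expected error is at most

$$\sqrt\eta+2\Delta\gamma+2\Delta\sqrt\eta/\gamma\le5\Delta\eta^{1/4}.$$

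Averaging the output law over the auxiliary marks in $\omega$ cannot increase its distance from $\mu_{N_1(o)}$. This proves (12). ∎

## 7 Proofs of the gate and conditional distribution lemmas

### 7.1 Proof of Lemma 6.1

Write $\lambda=\lambda_{vw}$, $\kappa=\kappa_{vw}$ and $\kappa'=\kappa_{wv}$.

**(a)** Feed the gate the outside entries of a partial transcript $\tau$. We claim that it produces the other entries with probability $\kappa(\tau)$, and does so while remaining open with probability $\alpha(\tau)$.

This holds for the empty transcript. An incoming message changes neither quantity.

Suppose that $v$ speaks next. Given the transcript, the gate's acceptance coins reveal nothing further about the inside player. Hence an open gate receives the proposal $z$ with probability $\lambda(z\mid\tau)$. The weight of sending $z$ and remaining open is therefore $\alpha(\tau z)$.

After this attempt, the total weight of being closed is

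$$\kappa(\tau)-\sum_z\alpha(\tau z)=\sum_z\big(\kappa(\tau z)-\alpha(\tau z)\big).$$

The summands are nonnegative by (9), and the closed gate assigns exactly these weights to the possible messages. The total weight of $\tau z$ is thus $\kappa(\tau z)$, which completes the induction.

**(b)** By the product rule, we may replace the outside player by the ideal player. Each message reaching the inside then has the conditional law prescribed by $\kappa'$, given the inside transcript. It comes from the outside player if the gate is open, and from the gate if it is closed. The resulting kernel is $\kappa'$.

**(c)** Let $\mathcal E$ be the set of complete transcripts that have a prefix $\tau$ with $(1-\gamma)\lambda(\tau)>\kappa(\tau)$. Summing over the shortest such prefixes gives

$$(\kappa\kappa')(\mathcal E)\le(1-\gamma)(\lambda\kappa')(\mathcal E).$$

Together with (10), this implies $(\lambda\kappa')(\mathcal E)\le\delta_v/\gamma$.

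For $\tau\notin\mathcal E$, recursion (9) gives $\alpha(\tau)=(1-\gamma)\lambda(\tau)$. The probability of staying open is therefore

$$\sum_\tau\alpha(\tau)\kappa'(\tau)\ge(1-\gamma)\Big(1-\frac{\delta_v}{\gamma}\Big)\ge1-\gamma-\frac{\delta_v}{\gamma}.\qquad∎$$

### 7.2 Proof of Lemma 6.2

Regard the entire branch on $v$'s side of $vw$, including $v$'s gate on that edge, as one player $O_{vw}$. We show by induction on $t$ that every $O_{vw}$ has kernel $\kappa_{vw}$ for $t$ rounds. There is nothing to prove at $t=0$.

Assume the claim for $t-1$. The players $O_{w'v}$, for neighbors $w'\ne w$ of $v$, occupy disjoint branches and so have independent randomness. By Lemma 6.1(b), the core of $v$ sees independent ideal players on these edges for $t-1$ rounds.

The core's messages through round $t$ depend only on messages received through round $t-1$. Hence the player inside the gate on $vw$ has kernel $\lambda_{vw}$ for $t$ rounds. Lemma 6.1(a) now proves the claim for $t$.

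It follows that each core faces independent ideal players on all its edges. Its record has the law (8), and Lemma 6.1(c) applies to each of its gates. ∎

## Appendix A. Proof of Proposition 4.1

We factor $\mathsf P_v$ in backward time and compare the result with the forward factorization (8).

**Step 1: Backward factorization.** The transcript $\tau_{vw}$ consists of the lists passed over $vw$ and the spins of its endpoints at every stage in which the edge is present.

These are also exactly the data that cross the edge when Definition 2.2 is implemented as follows. First announce the spins $\sigma^L$. Then, for $j=L,\dots,1$, pass the lists inward, perform (4)–(5) outward, and announce $\sigma^{j-1}$ on $F_{j-1}$.

Consider the branch on $w$'s side of $vw$. Start it from its marginal under $\mu$ and run this backward procedure, reading from $\tau$ whatever should come from $v$. Let $\beta_{wv}(\tau)$ be the probability that the branch produces its part of $\tau$. This is well defined because there are finitely many stages, each of finite range.

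By (2), the law of $\sigma^L$ has density $\psi_{vw}(\sigma_v^L,\sigma_w^L)$ with respect to the product of its two branch marginals. The product rule therefore gives

$$\mathsf P(\tau_{vw}=\tau)=\psi_{vw}\,\beta_{vw}(\tau)\,\beta_{wv}(\tau),\tag{13}$$

where $\psi_{vw}$ is evaluated at the final spins in $\tau$. Cutting all edges at $v$ in the same way gives

$$\mathsf P_v(S_v)=b_v(S_v)\prod_{w\sim v}\psi_{vw}\,\beta_{wv}(\tau_{vw}).\tag{14}$$

Here $b_v$ is $\pi_v(\sigma_v^L)$ times the probabilities of the draws (4)–(5) made by $v$.

**Step 2: The edge terms.** Dividing (14) by (8),

$$D_v=\mathsf E_{\mathsf P}\ln\frac{b_v}{f_v}+\sum_{w\sim v}g(w,v),\qquad g(w,v):=\mathsf E_{\mathsf P}\ln\frac{\psi_{vw}\beta_{wv}}{\kappa_{wv}}.\tag{15}$$

All kernels are at most one. By (7) and (13), their expected negative logarithms are at most $H(\tau_{vw})+\ln|\mathcal A|$. Thus $g$ is bounded uniformly in $\omega$.

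The same two identities show that

$$g(w,v)+g(v,w)=\mathsf E_{\mathsf P}\ln\psi_{vw}=I(\sigma_v;\sigma_w).$$

By (1),

$$\mathbb E\sum_{w\sim o}g(w,o)=\frac12\,\mathbb E\sum_{w\sim o}I(\sigma_o;\sigma_w)=\mathbb E\sum_{e=(o,v)}I(\sigma_o;\sigma_v),\tag{16}$$

where the last sum is over edges with tail $o$.

**Step 3: The vertex terms.** By Lemma 2.1, both $\sigma_o^0$ and $\sigma_o^L$ have the law $\pi_o$. Their contributions to $\mathsf E_{\mathsf P}\ln(b_o/f_o)$ cancel.

Suppose that $o$ lies in an updated block and is not its root. Let $p$ be its parent. By Lemma 2.1, both draws (5) and (6) have expected log-probability $-H(\sigma_o\mid\sigma_p,\sigma_{\partial(o)})$. These contributions also cancel.

The only remaining terms come from isolated edges $e=(o,v)$. By Lemma 2.1 again, each contributes

$$\begin{aligned}-H(\sigma_o\mid\sigma_{\partial_e})+H(\sigma_o\mid\sigma_v,\sigma_{\partial_e})&=-I(\sigma_o;\sigma_v\mid\sigma_{\partial_e})\\&=-I(\sigma_o;\sigma_v)+I(\sigma_v;\sigma_{\partial_e}).\end{aligned}\tag{17}$$

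The last equality holds because $o$ separates $v$ from $\partial_e$.

Combining (15)–(17) gives $\mathbb ED_o=\mathbb E\sum_{e\text{ with tail }o}c_e$. One more use of (1) moves $c_e$ to the head of $e$. This is the equality in (11).

**Step 4: The bound.** The boundary of an edge with head $o$ lies at distance $R+1$ from $o$. Isolated edges therefore contribute at most $\Delta\mathsf I_R$.

At most $\Delta^{2R+2}$ edges meet a ball of radius $2R$. Hence a given edge fails to be isolated with probability at most $\Delta^{2R+2}/L$. Since $c_e\le\ln|\mathcal A|$, the inequality in (11) follows. ∎

## Appendix B. Proof of Theorem 3

Call a vertex of a properly colored tree *$h$-frozen* if the colors at distance $h$ determine its color among the proper colorings of its $h$-ball.

**Step 1: Frozen vertices are doubly exponentially rare.** Let $p_h$ be the probability that the root of the limiting tree is $h$-frozen. Let $q_h$ be the corresponding probability for a child, within its own subtree. A frozen root carries $\ln k$ nats of information, so

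$$q_h\le p_h\le\mathsf I_h/\ln k\longrightarrow0.$$

A color is excluded at the root only if some child is frozen to that color in its subtree. Since $k\ge3$, an $(h+1)$-frozen root has at least two $h$-frozen children.

By symmetry of the colors, these events for different children are independent given the degree. The expected number of pairs of children is at most $d^2$. Thus

$$q_{h+1}\le p_{h+1}\le d^2q_h^2.$$

Once $d^2q_h<1$, iteration gives a constant $c>0$ such that, for all large $h$,

$$p_h\le\exp(-c2^h).\tag{18}$$

**Step 2: Small sets are sparse.** Fix $\theta\in(0,1/2]$, and put $m=\lceil(1+\theta)s\rceil\le3s$. In $G(n,d/n)$ or the configuration model, a given set of $s\le n/12$ vertices spans at least $m$ edges with probability at most $(C_1s/n)^m$. This follows from a union bound over the possible edges, and $C_1$ depends only on $d$.

The expected number of such sets is consequently at most $(C_2(s/n)^\theta)^s$, where $C_2\ge6$ also depends only on $d$. Put $c_0=1/(2C_2)$ and sum over $s$. With probability tending to one,

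$$\text{every nonempty set of }s\le c_0^{1/\theta}n\text{ vertices spans fewer than }(1+\theta)s\text{ edges}.\tag{19}$$

The statement transfers to the uniform regular graph, because the configuration model is simple with probability bounded away from zero.

**Step 3: Enclosing the errors.** By (18), we can fix $h\ge1$ such that $\theta=1/(4h+3)$ satisfies $p_h<\theta c_0^{1/\theta}$. Run the algorithm of Theorem 1 with $r=h$.

Call a vertex *good* if its $h$-ball induces a properly colored tree and it is not $h$-frozen. Let $U_0$ be the set of all other vertices. For sufficiently small $\epsilon$, Section 5.1 gives $|U_0|\le\theta c_0^{1/\theta}n$ with probability tending to one. If $U_0$ is empty, we are done.

Starting from $U=U_0$, repeat the following operation while possible. Find a path whose ends lie in $U$ and whose interior consists of between $1$ and $2h+1$ vertices outside $U$. Add that interior to $U$. The ends may coincide, in which case the path is a cycle.

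Each operation adds at least one more edge than it adds vertices. If there were $2|U_0|$ operations, the resulting set would satisfy

$$|U|\le(4h+3)|U_0|,\qquad |E(U)|\ge|U|+|U_0|\ge(1+\theta)|U|.$$

This contradicts (19). The procedure therefore stops with $|U|\le c_0^{1/\theta}n$.

**Step 4: Recoloring.** By (19), every nonempty subgraph of $G_n[U]$ has a vertex of degree at most two. We can therefore recolor $G_n[U]$ properly with three colors, greedily.

For each edge $vw$ with $v\in U$ and $w\notin U$, consider the branch of depth $h$ at $w$ pointing away from $v$. It is a tree because $w$ is good. These branches avoid $U$ and are pairwise disjoint, since otherwise Step 3 could continue.

As $w$ is not frozen, its branch has a proper coloring that preserves the colors at depth $h$ and gives $w$ a color different from the new color of $v$. Find this coloring by dynamic programming, separately in each branch.

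Every edge with a changed endpoint lies inside $U$, lies inside a branch, or joins a branch to $U$. All these edges are now properly colored. Every other edge joins two unchanged good vertices and was already properly colored. Each step takes polynomial time. ∎
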